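\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\tM}{\widetilde{\mathfrak{M}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Ai}{\mathcal{A}i}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\wt}{\widetilde}
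\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\PT}{PT}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lau}{Lau}
\DeclareMathOperator{\pr}{pr}

\title{Refined stable pairs on nodal $K3$ fibrations and Airy moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hodge-theoretic refinement of the stable pair invariants, in all fiber classes, of a projective Calabi--Yau threefold with a general nodal $K3$ fibration. We also compute the refined Donaldson--Thomas invariants of sheaves of any rank on its fibers. Each node contributes the cohomology of the symmetric powers of the Airy connection. We deduce a refined Pairs/Noether--Lefschetz correspondence. It corrects the one proposed by Katz, Klemm and Pandharipande, and shows that refined Gopakumar--Vafa invariants defined by virtual Poincar\'e polynomials can be negative.
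\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
On a $K3$ fibered Calabi--Yau threefold, stable pair invariants count curves in the fibers, and Donaldson--Thomas invariants count sheaves supported on the fibers. Gholampour, Sheshmani and Toda \cite{GST} related the two by a product formula. For irreducible classes on smooth fibrations they also evaluated the stable pair invariants, using the Kawai--Yoshioka formula \cite{KY} and the Noether--Lefschetz numbers of \cite{MP}. For nodal fibrations their evaluation is conditional. Pandharipande and Thomas \cite{PT} then proved a Pairs/Noether--Lefschetz correspondence in all classes for the nodal family used in their proof of the KKV conjecture. A formula for sheaves of higher rank was proposed in \cite{BCD}.

All these invariants are Euler characteristics of vanishing cycle cohomology, which carries a mixed Hodge structure. Katz, Klemm and Pandharipande \cite{KKP} proposed a refinement of the correspondence which records the weights, and made a complete conjecture for the STU model. For the non-compact threefold $K3\times\C$, the $K$-theoretic refinement is computed in \cite{Th}, and the BPS cohomology of one dimensional sheaves in \cite{DHKSV}. A compact Calabi--Yau $K3$ fibration necessarily has singular fibers. The numerical theory removes them by degeneration and perturbation. These methods do not apply to the refined invariants, which are not deformation invariant.

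In this article we compute the contribution of a nodal fiber directly. This determines the refined theory of the compact threefold in all fiber classes.

\subsection{Main result I: nodal fibers and Airy moments}
Let $X$ be a smooth projective threefold with $K_X=0$ and $H^1(\cO_X)=0$, and let $\pi\colon X\to\PP^1$ be a $K3$ fibration with fibers $X_c$. Let $\Lambda$ be the image of $\Pic X$ in the Picard group of a smooth fiber. Throughout, we assume that $\pi$ is a \emph{general nodal $K3$ fibration}. This means that each singular fiber $S$ has a single ordinary double point, and that its minimal resolution $\wt S$, with exceptional curve $e$, satisfies
\begin{equation}\label{general}
\Pic\wt S=\Lambda\oplus\Z e .
\end{equation}
A hypothesis of this kind is also made in \cite{PT}. It holds for a very general divisor of bidegree $(4,2)$ in $\PP^3\times\PP^1$, and for a very general STU model.

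Let $N$ be the number of singular fibers, and let $X'\to C'$ be the family of smooth fibers. We record a fiber curve class by its degree $\beta\in\Lambda^\vee\supset\Lambda$. We fix an ample class $H$ and write $\beta>0$ if $H\beta>0$.

The refined invariants are virtual Hodge polynomials $\e(-)$ in $x,y$, with rational exponents, and $\LL^{1/2}=-(xy)^{1/2}$. We put
\[
\sH_h=\LL^{-h}\e(\Hilb^h K3),\qquad
\sM_\kappa=\sum_{j=1}^{\kappa}(x/y)^{\frac{j}{\kappa+1}-\frac12},
\]
with $\sH_h=0$ for $h<0$. Let $\Ai$ be the rank two Airy connection on $\A^1$, normalized to have weight zero and trivial determinant. We put
\[
\sA_k=\LL^{-1/2}\,\e\bigl(H^*(\A^1,\Sym^{2k}\Ai)\bigr).
\]
Thus $\sA_0=\LL^{-1/2}$. For $k\ge1$, a theorem of Sabbah and Yu \cite[Theorem 1.1]{SY} gives
\begin{equation}\label{SY}
\sA_k=\sum_{1\le i<k/2}\Bigl((x/y)^{\frac{2k+3-4i}{6}}+(y/x)^{\frac{2k+3-4i}{6}}\Bigr)
-\begin{cases}\LL^{1/2}&k\text{ even},\\ 0&k\text{ odd}.\end{cases}
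\end{equation}
Write $h(\alpha)=\alpha^2/2+1$ for a vector $\alpha$ in an even lattice. We define
\begin{align*}
\mathsf G_h&=\LL^{-h-1/2}\,\e\bigl(\Hilb^h(X'/C')\bigr)
+N\sum_{k\ge0}\sA_k\bigl(\sH_{h-k^2}-\sH_{h-(k+1)^2}\bigr),\\
\Omega_{\beta,j}&=\sum_{(c,\alpha)}\sM_{\kappa(c,\alpha)}\,\sH_{h(\alpha)-j}
+\begin{cases}\mathsf G_{h(\beta)-j}&\beta\in\Lambda,\\0&\beta\notin\Lambda.\end{cases}
\end{align*}
The last sum is finite. It runs over $c\in C'$ and classes $\alpha\in\Pic(X_c)\setminus\Lambda$ of degree $\beta$. The integer $\kappa(c,\alpha)$ is the order of vanishing at $c$ of the period of $\alpha$.

\begin{theorem}[Theorem~\ref{thm:sheaves}]\label{A}
Let $r\ge0$, $\beta>0$ and $(r,a)\ne(0,0)$. The refined BPS invariant of semistable sheaves on $X$ with Chern character $(0,r[X_c],\beta,a-r)$ is $\Omega_{\beta,ra}$.
\end{theorem}

The class $(r,\beta,a)$ need not be primitive, and the smooth fibers need not be transverse to the Noether--Lefschetz divisors.

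\subsection{Main result II: product expansion formula}
Let
\[
\PT(X)=\sum_{n,\beta}[\mathcal P_n(X,\beta)]_{\vir}\,q^nt^\beta
\]
be the series of refined stable pair invariants in fiber classes, defined in Section~\ref{sec:refined}. Put $[m]=(\LL^{m/2}-\LL^{-m/2})/(\LL^{1/2}-\LL^{-1/2})$.

\begin{theorem}[Theorem~\ref{thm:wall}]\label{B}
We have
\begin{equation}\label{product}
\PT(X)=\Exp\Bigl(\sum_{\beta>0}\ \sum_{r\ge0,\ a>0}[r+a]\,\Omega_{\beta,ra}\,q^{a-r}t^\beta\Bigr).
\end{equation}
\end{theorem}

At $x=y=1$ this is the product formula of \cite[Theorem 3]{GST}, with all of its exponents evaluated.

\subsection{Main result III: refined Pairs/Noether--Lefschetz correspondence}
The virtual Poincar\'e polynomial is the specialization $x^iy^j\mapsto(-u)^{i+j}$, so that $\LL^{1/2}\mapsto u$. The refined Gopakumar--Vafa invariants \cite{CKK,KKP} are defined by writing the specialization of $\Log\PT(X)$ as
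\[
\sum_{\beta>0}\frac{q\,\mathsf N^\beta\,t^\beta}{(1-uq)(1-u^{-1}q)},\qquad
\mathsf N^\beta=\sum_{j_L,j_R}\mathsf N^\beta_{j_L,j_R}[j_L]_q[j_R]_u ,
\]
where $[j]_u=u^{-2j}+u^{-2j+2}+\dots+u^{2j}$.

Let $\rho$ be the rank of $\Lambda$. Let $I(\qq)$ be the Hilbert series of the $O(22-\rho)$-invariants in $\Sym(\bigoplus_{n\ge1}\C^{22-\rho}\qq^n)$. Put
\[
\Pi=\prod_{n\ge1}\prod_{\pm,\pm}(1-u^{\pm1}q^{\pm1}\qq^n)^{-1},\qquad
\mathsf E=\prod_{n\ge1}(1-\qq^n),
\]
and define $R_h$ and $D_h$ by
\[
\sum_hR_h\qq^h=\frac{\Pi}{\mathsf E^{20}},\qquad
\sum_hD_h\qq^h=\Pi\cdot\Bigl(\frac{I(\qq)}{\mathsf E^{\rho-2}}-\frac{N}{\mathsf E^{20}}\sum_{k\ge2}(-1)^k\qq^{k^2}\Bigr).
\]
The first series is the Kawai--Yoshioka product.

\begin{theorem}[Theorem~\ref{thm:NL}]\label{Cthm}
For every $\beta>0$ we have
\begin{equation}\label{PNL}
\mathsf N^\beta=\sum_hNL^\pi_{h,\beta}\,R_h+
\begin{cases}(u+2+u^{-1})\,D_{h(\beta)}&\beta\in\Lambda,\\0&\beta\notin\Lambda.\end{cases}
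\end{equation}
For a very general STU model and $\beta^2=6$, this gives $\mathsf N^\beta_{0,1/2}=-520$.
\end{theorem}

The conjecture of \cite{KKP} for the STU model has the shape \eqref{PNL}, with $D_h$ replaced by a universal summand of $R_h$. The true $D_h$ depends on the monodromy and on the number of nodes, and it has negative multiplicities. So, for orientations compatible with direct sums, that conjecture fails. So does the non-negativity of $\mathsf N^\beta_{j_L,j_R}$ expected in \cite{KKP}. The negative terms come from the impure classes in \eqref{SY}.

\subsection{Summary}
Near a nodal fiber, the stack of sheaves on $X$ is the critical locus of a potential containing $\tr(\omega Y-Y^3/3)$, the exponent of Kontsevich's matrix Airy integral \cite{Ko}. We evaluate this integral by Springer theory, and compare the answer with moduli of perverse coherent sheaves on $\wt S$. Nakajima \cite{Na} used a comparison with the resolution in a similar spirit, to compute Euler numbers of Hilbert schemes of singular surfaces. The resulting surface invariants are computed from \cite{DHKSV}. The passage from sheaves to pairs follows Toda's wall-crossing \cite{To2,GST}.

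We do not remove the hypothesis \eqref{general}. Without it the local potential need not be quasi-homogeneous, and the argument of Section~\ref{sec:airy} does not apply.

\subsection{Notation and convention}
We work over $\C$. A \emph{Hodge complex} is a complex of monodromic mixed Hodge modules, with the Thom--Sebastiani tensor product \cite{KS,DM}. Their Grothendieck group on $B$, completed in $\LL^{-1}$, is denoted by $K(B)$. It embeds in the corresponding group of exponential mixed Hodge modules, in which a function $f$ defines a rank one object $\exp(f)$.

The polynomial $\e$ is the alternating sum of Hodge numbers. Here a class of type $(i,j)$ with monodromy exponent $0<\lambda<1$ counts as $x^{i+\lambda}y^{j+1-\lambda}$. We write $\int_B=\e(H_c^*(B,-))$. In the plethystic exponential $\Exp$ and its inverse $\Log$, the line elements are the monomials in $x$, $y$, $-q$ and the other formal variables.

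For a commutative monoid $M$, convolution makes $K(M)$ a $\lambda$-ring. We use the usual \emph{Euler product formula}. Let $\cV_m$, $m>0$, be complexes on $B$, and let $\Delta\colon B\to\Sym^mB$ be the diagonal. The class on $\Sym B$ which restricts to $\boxtimes_j\cV_{m_j}$ on each stratum $\{\sum m_jb_j\}$ is
\begin{equation}\label{euler}
\Exp\bigl(\Delta_*\Log(1+\textstyle\sum_m\cV_m)\bigr).
\end{equation}
The inner $\Log$ uses the tensor product on $B$. The same formula holds relative to a monoid.

\section{Sheaves on smooth $K3$ fibrations}

\subsection{Refined invariants}\label{sec:refined}
The stack of objects of $D^b(X)$ without negative self-extensions is d-critical \cite{BBBJ}. It has orientations compatible with direct sums \cite{JU}. We fix any one of them, and let $\varphi$ be the resulting Hodge complex of vanishing cycles. For a constructible set $\mathfrak Z$ of finite type, put $[\mathfrak Z]_{\vir}=\int_{\mathfrak Z}\varphi$. The stack $\mathcal P_n(X,\beta)\times B\C^*$ is open in our stack. We define $[\mathcal P_n(X,\beta)]_{\vir}$ to be $\LL^{1/2}-\LL^{-1/2}$ times its invariant.

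We use the integral identity \cite[Theorem 1.2]{De} (see also \cite{KPS}) in the following form. Let $\mathfrak Z_1,\mathfrak Z_2$ be sets as above, of objects of classes $v_1,v_2$ in a common heart. Let $\mathfrak Z$ be the set of extensions with subobject in $\mathfrak Z_1$ and quotient in $\mathfrak Z_2$. If each member of $\mathfrak Z$ has only one such subobject, then
\begin{equation}\label{integral}
[\mathfrak Z]_{\vir}=\LL^{-\chi(v_2,v_1)/2}\,[\mathfrak Z_1]_{\vir}[\mathfrak Z_2]_{\vir}.
\end{equation}

A sheaf with Chern character $(0,r[X_c],\beta,a-r)$ is said to have class $v=(r,\beta,a)$. Its Euler characteristic is $r+a$, and the Euler form vanishes on such classes. Let $\M(v)$ be the stack of $H$-Gieseker semistable sheaves of class $v$. The refined BPS invariants $\Omega(v)$ are defined by
\begin{equation}\label{BPSdef}
1+\sum_v[\M(v)]_{\vir}T^v=\Exp\Bigl(\sum_v\frac{\Omega(v)\,T^v}{\LL^{1/2}-\LL^{-1/2}}\Bigr),
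\end{equation}
where $v$ runs over the classes with a fixed reduced Hilbert polynomial. By \eqref{integral}, Harder--Narasimhan filtrations give commutative factorizations of such series. Hence $\Omega(v)$ does not depend on $H$, exactly as in \cite[Lemma 4.3]{GST}.

The following lemma lets us work with classical moduli stacks, without identifying their d-critical structures. Its proof uses Kuo's vector field \cite{Kuo}.

\begin{lem}\label{kuo}
Let a connected reductive group $G$ act on an affine scheme $R$ with a fixed point $o$. Near $o$, the Hodge complexes of any two oriented d-critical structures on $[R/G]$ are joined by a topologically constant family of Hodge complexes.
\end{lem}

In particular the underlying constructible complexes are isomorphic. Local systems derived from them have the same Hodge numbers, and this holds equivariantly when the monodromy is finite.

\begin{proof}
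Embed $R$ equivariantly in a smooth scheme with the same tangent space at $o$, and let $J$ be its ideal. By \cite[Proposition 2.7]{Jo} and averaging, the two structures are given by invariant functions $f_0,f_1$ which vanish on $R^{\rm red}$ and have Jacobian ideal $J$. The orientations contribute double covers. These are trivial near $o$ because $G$ is connected.

Put $g=f_1-f_0$ and $f_\tau=f_0+\tau g$. By Nakayama's lemma, $f_\tau$ has Jacobian ideal $J$ near $o$ for all but finitely many $\tau\in\C$. Join $0$ to $1$ by a path avoiding the exceptions.

Let $\mathbf y\in R$. Since $dg$ has coefficients in $J$ and $g(\mathbf y)=0$, the valuative criterion shows that $g$ is integral over $\mathfrak m_{\mathbf y}J$. Hence the vector field $-g\,\overline{\nabla f_\tau}/|\nabla f_\tau|^2$ is $O(|\mathbf x-\mathbf y|)$ as $\mathbf x\to\mathbf y$. It therefore extends continuously by zero over $R$, and has unique trajectories by Gronwall's inequality. Its flow fixes $R$ and trivializes the family $f_\tau$ topologically.

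So the vanishing cycle complex of $(\mathbf x,\tau)\mapsto f_\tau(\mathbf x)$ is constant along the path, and restricts to that of each $f_\tau$. These properties are $G$-invariant, so they hold on a saturated neighborhood of $o$.
\end{proof}

\subsection{Local structure}\label{sec:local}
Let $\mathcal S$ be a smooth family of $K3$ surfaces over $\C[[s]]$, with projective special fiber $S$ and relative symplectic form $\sigma$. Let $E_i$ be finitely many coherent sheaves on $S$, or perverse coherent sheaves as in Section~\ref{sec:conifold}, with $\dim\Hom(E_i,E_j)=\delta_{ij}$. Choose a quiver $Q$ whose double $\overline Q$ has $\dim\Ext^1_S(E_i,E_j)$ arrows from $i$ to $j$. Put
\[
\mu=\sum_{\xi\in Q}[\xi,\xi^*],\qquad \lambda_i=\int c_1(E_i)\wedge\sigma\in s\C[[s]].
\]

\begin{prop}\label{normal}
The category of iterated extensions of the $E_i$ on $\mathcal S$ is equivalent, linearly over $\C[[s]]$, to the category of finite dimensional nilpotent modules over $\C\overline Q[s]/(\mu-\sum\lambda_i1_i)$.
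\end{prop}

For $s=0$ this is well known. The proof below is a curved version of the cyclicity argument for formality; compare \cite{BMM}.

\begin{proof}
The category has finite length, so it is the module category of a complete basic $\C[[s]]$-algebra. This algebra is the hull of the functor of non-commutative deformations of the collection $(E_i)$ along $\mathcal S$; see \cite{Ka}. We compute the hull by Kuranishi's method.

Let $P$ be the direct sum of finite locally free resolutions of the $E_i$, equipped with Chern connections. Trivialize $\mathcal S$ differentiably. Let $L$ be the algebra of relative $(0,*)$-forms with values in $\mathcal End\,P$. Let $D$ be the sum of the $(0,1)$-part of the connection and the differential of $P$. Its curvature $\Theta$ lies in $sL^2$. The functional $\Tr=\int\mathrm{str}(-)\wedge\sigma$ kills $DL$ and supercommutators. By Chern--Weil theory, after scaling $\Tr$ by a constant we have $\Tr(1_i\Theta)=-\lambda_i$.

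Let $F$ be the completion of $\C\overline Q[s]$ at the ideal $\mathfrak n$ generated by $s$ and the arrows. Choose a contraction of $(L/s,D_0)$ onto its cohomology, with homotopy $\eta$. Kuranishi's recursion gives $\alpha\in L^1\widehat\otimes\,\mathfrak n$, tautological to first order in the arrows, such that
\[
\Phi=\Theta+D\alpha+\alpha^2
\]
satisfies $\eta\Phi=0$. The hull is $F/\mathfrak a$, where $\mathfrak a$ is generated by the cohomology components of $\Phi$. There is one component for each vertex, since $\Ext^2_S(E_i,E_j)$ is dual to $\Hom(E_j,E_i)$.

The Bianchi identity $D\Phi+[\alpha,\Phi]=0$ shows that $\Phi$ differs from its cohomology part by $-\eta((D-D_0)\Phi+[\alpha,\Phi])$. By iteration, this difference has coefficients in $\mathfrak{na}+\mathfrak{an}$. Therefore $\mathfrak a$ is also generated by
\[
\Tr\Phi=-\textstyle\sum\lambda_i1_i+\Tr(\alpha^2).
\]

The pairing $\Tr$ on $L^1$ is antisymmetric and induces Serre duality. So $\Tr(\alpha^2)$ is a sum of commutators of paths, with leading term $\mu$ in a suitable basis. Thus it equals $\mu+\sum_{\xi\in\overline Q}[\xi,f_\xi]$ with $f_\xi\in\mathfrak n^2$. The substitution $\xi\mapsto\xi+f_{\xi^*}$, $\xi^*\mapsto\xi^*-f_\xi$ for $\xi\in Q$ preserves this form and raises the order of the $f_\xi$. Iterating it removes them.
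\end{proof}

Let $z$ be a coordinate on $\PP^1$ at a smooth fiber. Suppose that the Mukai vectors of the $E_i$ are multiples $m_i\gamma_0$ of one vector, whose period vanishes to order $\kappa\le\infty$. Rescale $\sigma$ so that this period is $z^\kappa$. The modules $(V_i)$ in Proposition~\ref{normal} are then the critical points of
\begin{equation}\label{Wsmooth}
W=\tr(\omega\mu)-\frac1{\kappa+1}\sum_im_i\tr\omega_i^{\kappa+1},
\end{equation}
where $\omega=(\omega_i)\in\bigoplus\mathfrak{gl}(V_i)$ is the action of $z$. The last term is omitted if $\kappa=\infty$.

Put $G=\prod GL(V_i)$. The equivalence identifies the formal neighborhood of $\bigoplus E_i\otimes V_i$ in the stack of sheaves with that of $0$ in $[\mathrm{Crit}\,W/G]$. By equivariant Artin approximation \cite{AHR}, the two stacks have a common \'etale neighborhood, which we call a \emph{chart}. Approximation allows finitely presented extra data, so we require a chart to identify $z$ with $\omega$. At a polystable sheaf we also take it to be Cartesian over the good moduli spaces, by Luna's lemma. By Lemma~\ref{kuo}, we may compute in a chart with the vanishing cycle complex $\varphi_W$ of $W$.

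\subsection{Sheaves on $K3$ surfaces}\label{sec:K3}
Let $\gamma$ be a Mukai vector on a projective $K3$ surface, and take a $\gamma$-generic Gieseker or Bridgeland stability condition. The moduli space $M^s_\gamma$ of stable objects is non-empty exactly when $\gamma^2>0$, or $\gamma$ is primitive with $\gamma^2\ge-2$. It is then smooth of dimension $2h(\gamma)$, connected and simply connected. The Gieseker moduli space of semistable sheaves is also simply connected. See \cite{PR} for sheaves. For Bridgeland stability, use the birational maps of \cite{BM,MZ}, which are isomorphisms in codimension one.

We need the $\chi$-independence theorem of \cite{DHKSV} in families and in all ranks. Let $\mathcal S\to B$ be a smooth polarized family of $K3$ surfaces over a smooth curve. Let $\gamma_0$ be a primitive Mukai vector whose $c_1$ comes from $\Pic\mathcal S$, and put $h_m=h(m\gamma_0)$. From now on, series in $T$ are truncated at a fixed order, and stability is generic for the finitely many classes involved. Let $\cV_m$ be $\LL^{1-h_m}$ times the direct image to $B$, with compact supports, of the constant sheaf on the relative stack of semistable sheaves of class $m\gamma_0$.

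\begin{prop}\label{family}
In $K(B)$ we have
\[
\Log\Bigl(1+\sum_m\cV_mT^m\Bigr)=\frac{\LL}{\LL-1}\sum_m\LL^{-h_m}[\Hilb^{h_m}(\mathcal S/B)\to B]\,T^m .
\]
\end{prop}

\begin{proof}
If $\gamma_0^2<-2$ the stacks are empty. If $\gamma_0^2=-2$ their fibers are $BGL_m$, and the formula is Euler's identity. If $\gamma_0^2=0$ they parametrize twisted sheaves of finite length on the $K3$ family $M^s_{\gamma_0}$. The formula then follows from the Feit--Fine formula and $H^2(M^s_{\gamma_0})=\gamma_0^\perp/\gamma_0$.

Assume $\gamma_0^2>0$, and let $\gamma=m\gamma_0$. By the charts with $\kappa=\infty$, the relative stack is a product over $B$, locally on its good moduli space. That space is proper over $B$. So the Borel--Moore homology groups of the fibers form local systems.

Let $\mathbf A=\Sym(\bigoplus_{i\ge1}H^*(S,\Q))$ act on these groups through the K\"unneth components of the Mukai vector of the universal sheaf. Let $\mathfrak t(\gamma)=\mathbf A/J_\gamma$ be the submodule generated by the reduced virtual class. This class, the action and the Hall product are defined relatively over $B$, so they are flat. They are also preserved by Fourier--Mukai equivalences of categories of semistable sheaves. Derived duality preserves them up to signs and reversal of the product.

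For $\gamma_0$ of rank zero, \cite[Theorems 1.4--1.6]{DHKSV} give the following.
\begin{enumerate}
\item[(a)] The symmetrized Hall product identifies $\Sym(\bigoplus_m\mathfrak t(m\gamma_0))$ with the total Borel--Moore homology.
\item[(b)] The Hecke operator of an ample class is a graded isomorphism $\mathfrak t(0,\alpha,n)\cong\mathfrak t(0,\alpha,n+1)$.
\end{enumerate}
Any two generic triples (surface, Mukai vector, polarization) with the same $m$ and $\gamma_0^2$ are joined by a chain of deformations and of Fourier--Mukai equivalences or dualities which preserve semistability \cite{PR}. Hence (a) holds in all ranks. The isometries induced by closed chains are Zariski dense in $O(\gamma^\perp)$ \cite{OPR}, and they preserve $J_\gamma$. So $\mathfrak t(\gamma)$ is a graded representation of $O(23)$ which depends only on $m$ and $\gamma_0^2$.

Apply (b) to $(0,mH,n)$ over the moduli of polarized $K3$ surfaces of degree $\gamma_0^2$. The Hecke correspondence exists in families. So (b) commutes with the monodromy, which is Zariski dense in $O(21)$. Therefore the restriction of $\mathfrak t(\gamma)$ to $O(21)$ depends only on $\gamma^2$. It thus agrees with that of
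\[
\mathfrak t(1,0,1-h_m)=H^*(\Hilb^{h_m}S)\otimes H^*(B\C^*),
\]
where the equality is Markman's theorem \cite{Ma}.

Finally, the monodromy and the Hodge structures of our family fix a non-degenerate plane in $\gamma^\perp$. By Witt's theorem they factor through a conjugate of $O(21)$. Hence $\mathfrak t(\gamma)$ and $\mathfrak t(1,0,1-h_m)$ are isomorphic variations of Hodge structure on $B$. The proposition follows by dualizing (a).
\end{proof}

The logarithm of the corresponding series on a fixed surface is independent of the Bridgeland stability condition, and agrees with the one for sheaves \cite{To1}. So for the stacks $\M_S(m\gamma_0)$ of semistable objects in any generic stability condition,
\begin{equation}\label{surface}
1+\sum_m\LL^{1-h_m}\e(\M_S(m\gamma_0))T^m=\Exp\Bigl(\frac{\LL}{\LL-1}\sum_m\sH_{h_m}T^m\Bigr).
\end{equation}

\section{Sheaves on nodal $K3$ fibrations}

\subsection{Conifold transition}\label{sec:conifold}
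Let $S$ be a nodal fiber and let $z$ be a coordinate at its image. Let $X_0$ be the base change of a neighborhood of $S$ by $z=s^2$. A small resolution $\varpi\colon\wt X\to X_0$ is a smooth $K3$ family with special fiber $\wt S$. The period of $e$ is $s$ times a unit of $\C[[z]]$. We rescale $\sigma$ so that it is $2s$.

We use the category of perverse coherent sheaves which contains $\cO_e(-1)$. Near the node it is the category of modules over a sheaf of algebras, and $\mathbf R\varpi_*$ is multiplication by an idempotent \cite{VdB}. This functor is the Serre quotient by the sums of copies of $\cO_e(-1)$. Thus each sheaf $E$ on $S$ has a unique lift $\wt E$ to $\wt S$ with no subobject or quotient $\cO_e(-1)$, and lifting preserves $\Hom$.

Put $\delta=(0,e,0)$ and $\wt\Lambda=\Z\oplus\Lambda\oplus\Z$. By \eqref{general}, the Mukai vector of $\wt E$ is $v-k\delta$ with $v\in\wt\Lambda$, and $2k=\dim\Ext^1(\wt E,\cO_e(-1))$.

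Let $E_i$ be distinct stable sheaves on $S$ with the same reduced Hilbert polynomial, and let $k_i$ be their invariants. Let $Q$ be the quiver of the $\wt E_i$. For vector spaces $V_i$ put $V^+=\bigoplus V_i\otimes\C^{2k_i}$. Consider the potential
\begin{equation}\label{Wnodal}
W=\tr(\omega\mu)+\tr_{V^+}(\omega Y-Y^3/3),\qquad Y\in\mathfrak{gl}(V^+).
\end{equation}

\begin{prop}\label{nodalform}
The category of iterated extensions of the $E_i$ on $X$ is equivalent to the category of nilpotent modules over the Jacobi algebra of \eqref{Wnodal}, with $z$ acting as $\omega$.
\end{prop}

\begin{proof}
Let $A$ be the complete basic algebra of the first category, and let $A'$ be the completed Jacobi algebra. Apply Proposition~\ref{normal} to the $\wt E_i$ together with $\cO_e(-1)$. The new quiver $Q^+$ has an extra vertex $\infty$, and its double has extra maps $b\colon V^+\to V_\infty$ and $b^*\colon V_\infty\to V^+$. Periods of classes in $\Lambda$ vanish. After a choice of signs, the relations are
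\[
\mu_i+\tr_i(b^*b)=-2k_is,\qquad bb^*=-2s,
\]
where $\tr_i$ is the partial trace over $\C^{2k_i}$.

Passing to the Serre quotient removes the vertex $\infty$. The resulting corner algebra is generated over $\C\overline Q[s]$ by the entries of $Y=b^*b+s$. Its relations are
\[
\mu_i+\tr_iY=0,\qquad Y^2=s^2 .
\]
These are the Jacobi relations with $\omega=s^2$. A sheaf on $X_0$ is a sheaf on $X$ with a square root of $z$. So we have shown that $A[\sqrt z]\cong A'[\sqrt z]$ over $\C[[s]]$.

This algebra has two involutions $\iota,\iota'$, with fixed algebras $A$ and $A'$. Both negate $s$, and both are the identity modulo $s$. Thus $g=\iota\iota'$ is pro-unipotent, and has a unique pro-unipotent square root. Since $\iota'g\iota'=g^{-1}$, we get $g^{1/2}\iota'g^{-1/2}=\iota$. Hence $A\cong A'$, compatibly with the given identification modulo $s$.
\end{proof}

\subsection{The matrix Airy integral}\label{sec:airy}
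We now treat the potentials \eqref{Wsmooth} and \eqref{Wnodal} together. Let $M_W$ be the monoid of semisimple modules over the Jacobi algebra, and let $p$ be the semisimplification map.

In the nodal case, consider the stack of modules over the preprojective algebra of $Q^+$ for which $b$ is surjective. It maps to the critical locus of $W$ by $\omega=0$, $Y=b^*b$. We grade it by $d=(\dim V_i)$ and $k=\frac12\dim V^+-\dim V_\infty$, and write $\wt p_{d,k}$ for its map to $M_W$. In the smooth case we make the same definitions with $V^+=0$. Let $\chi$ be the value of the Euler form of $Q^+$ on the dimension vector. Define classes $\BPS_d$ and $\cB_{d,k}$ in $K(M_W)$ by
\begin{equation}\label{localBPS}
\begin{aligned}
p_!\varphi_W&=\Exp\Bigl(\sum_d\frac{\BPS_d}{\LL^{1/2}-\LL^{-1/2}}\Bigr),\\
\sum_{d,k}\LL^{\chi}(\wt p_{d,k})_!\Q\;\zeta^k&=\Exp\Bigl(\frac{\LL}{\LL-1}\sum_{d,k}\cB_{d,k}\zeta^k\Bigr).
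\end{aligned}
\end{equation}

The classes $\BPS_d$ are Verdier self-dual by the integrality theorem \cite[Theorem A]{DM}. The second series is the series of all preprojective modules divided by that of the modules supported at $\infty$. To see this, filter a module by the submodule generated by the $V_i$. So the $\cB_{d,k}$ are direct images of preprojective BPS sheaves under finite maps, and they too are self-dual \cite{Da1}.

Let $M_Q$ be the monoid of semisimple representations of $Q$. Let $\iota\colon M_Q\to M_W$ be the inclusion given by $\xi^*=\omega=Y=0$. Below, $\sM_\kappa$ and $\sA_k$ also stand for Hodge structures with these Hodge numbers, and $\sM_\infty=\LL^{-1/2}$.

\begin{prop}\label{localformula}
In $K(M_Q)$ we have
\[
\iota^*\BPS_d=
\begin{cases}
\sM_\kappa\,\iota^*\cB_{d,0}&\text{for \eqref{Wsmooth}},\\
\sum_{k\ge0}\sA_k\,\iota^*(\cB_{d,k}-\cB_{d,k+1})&\text{for \eqref{Wnodal}}.
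\end{cases}
\]
\end{prop}

The first case is a relative form of calculations in \cite{DP,Da2}. For the second we use Laumon's sheaves \cite{La}.

Let $\mathfrak g=\mathfrak{gl}_n$ and $\mathfrak t=\A^n$. Let $\Ind$ be pull-back and push-forward along $\mathfrak t\leftarrow\wt{\mathfrak g}\to\mathfrak g$, where $\wt{\mathfrak g}$ is the Grothendieck--Springer resolution. Its kernel is the shifted intersection complex of $\mathfrak t\times_{\mathfrak t/S_n}\mathfrak g$, which is $S_n$-equivariant. For a complex $\cF$ on $\A^1$ put $\Lau(\cF)=\Ind(\cF^{\boxtimes n})^{S_n}$. Let $\FT$ be the Fourier transform on a vector space, normalized by $\LL^{-\dim/2}$. In particular $\Ai=\FT\exp(-Y^3/3)$ for $n=1$. The next lemma is a form of a standard fact; compare \cite{Br}.

\begin{lem}\label{fourier}
We have $\FT\Lau(\cF)\cong\Lau(\FT\cF)$. In particular,
\[
\FT\exp(-\tr Y^3/3)\cong\Lau(\Ai).
\]
\end{lem}

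\begin{proof}
Integrating $\exp(\tr\omega Y)$ over the nilradical of a Borel subalgebra gives $\LL^{n(n-1)/2}$ if $\omega$ lies in that subalgebra, and zero otherwise. So $\FT\circ\Ind$ and $\Ind\circ\FT$ have the same kernel. This kernel has only scalar endomorphisms. Its two equivariant structures therefore differ by a character of $S_n$, which does not depend on $\cF$.

To find the character, take $\cF=\Q$. Then $\FT\Lau(\cF)$ is the skyscraper $\LL^{n^2/2}$ at $0$. Since $\LL^{1/2}$ is odd, $\Lau(\FT\cF)$ is $\LL^{n/2}$ times the sign component of the cohomology of the flag variety. This is again $\LL^{n^2/2}$, whereas the invariant component would give $\LL^{n/2}$. So the character is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{localformula}]
Give $(\xi,\xi^*,\omega)$ the weights $(0,\kappa,1)$ in the smooth case, or $(0,1,1)$ if $\kappa=\infty$. Give $(\xi,\xi^*,\omega,Y)$ the weights $(0,1,2,1)$ in the nodal case. Then $W$ is homogeneous of positive weight, and $\C^*$ contracts $M_W$ along the projection $\pr\colon M_W\to M_Q$. Hence $\pr_!=\iota^!$ on our classes. Also $\pr_!p_!\varphi_W$ is the normalized direct image of $\exp(W)$, since homogeneity identifies the local and global Milnor fibers; see \cite{DP}.

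Let $\mathfrak E$ be the stack of representations of $Q$ with an endomorphism $\omega$. For $\cF$ on $\A^1$, pull back $\Lau(\cF)$ to $\mathfrak E$ by $\omega|_{V^+}$. Let $\mathcal Z(\cF)$ be the class of its direct image on $M_Q$, with compact supports.

Both $\mathfrak E$ and $\Lau(\cF)$ factorize over the generalized eigenspaces of $\omega$. Where $\omega$ has a single eigenvalue, $\Lau(\cF)$ is a sum of Schur functors $\mathbb S_\lambda\cF$ of that eigenvalue, tensored with summands of the Springer sheaf. So \eqref{euler} gives
\begin{equation}\label{schur}
\Log\mathcal Z(\cF)=\sum_d\ \sum_{\lambda\vdash\dim V^+}b_{d,\lambda}\,[H_c^*(\A^1,\mathbb S_\lambda\cF)],
\end{equation}
where the classes $b_{d,\lambda}\in K(M_Q)$ do not depend on $\cF$.

We compute $\pr_!$ of both series in \eqref{localBPS}, beginning with the nodal case. In the first series, integration over $\xi^*$ restricts us to $\mathfrak E$ and cancels the normalizing power of $\LL$, except for $\LL^{-(\dim V^+)^2/2}$. Integration over $Y$ then gives $\mathcal Z(\Ai)$, by Lemma~\ref{fourier}.

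In the second series, the fiber over a representation of $Q^+$ is dual to its space of self-extensions. Multiplying by $\LL^\chi$ replaces this fiber by the space of endomorphisms. These are the endomorphisms $\omega$ of the $Q$-representation which preserve $\ker b\subset V^+$. Summing over such subspaces gives $\mathcal Z(\Q\zeta^{1/2}\oplus\Q\zeta^{-1/2})$.

In both series $\cF$ has rank two and trivial determinant. So only partitions with at most two rows occur, and $\mathbb S_\lambda\cF=\Sym^{2k}\cF$ with $2k=\lambda_1-\lambda_2$. Write $b_{d,k}$ for $b_{d,\lambda}$. Then \eqref{schur} gives
\begin{align*}
\pr_!(\cB_{d,k}-\cB_{d,k+1})&=(\LL-1)\,b_{d,k},\\
\pr_!\BPS_d&=(\LL-1)\sum_{k\ge0}b_{d,k}\,\LL^{-1/2}[H_c^*(\A^1,\Sym^{2k}\Ai)].
\end{align*}
Eliminate $b_{d,k}$ and apply Verdier duality. This replaces $\iota^!$ by $\iota^*$ and $H_c^*$ by $H^*$, and proves the nodal case.

In the smooth case $V^+=0$. The Euler factor at $z\in\A^1$ is multiplied in degree $d$ by the line element $\exp(-\sum m_id_i\,z^{\kappa+1}/(\kappa+1))$. Its cohomology, times $\LL^{-1/2}$, is $\sM_\kappa$. The rest of the argument is unchanged.
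\end{proof}

\subsection{Contribution of a single fiber}\label{sec:single}
Fix a fiber $S$ and a primitive vector $\gamma_0$, in one of the following situations.
\begin{enumerate}
\item[(i)] $S=\wt S$ is smooth, $\gamma_0$ is a Mukai vector on $S$ whose period vanishes to order $\kappa$, and we use a generic twisted Gieseker stability on $S$.
\item[(ii)] $S$ is nodal, $\gamma_0\in\wt\Lambda$, and we use Gieseker stability for a generic $H$.
\end{enumerate}
Let $\M_m$ be the stack of semistable sheaves on $X$ of class $m\gamma_0$ which are set-theoretically supported on $S$. Let $p\colon\coprod\M_m\to M$ be the map to the monoid of polystable sheaves. Stable sheaves are killed by $z$, so they are $\cO_S$-modules.

\begin{prop}\label{single}
The coefficient of $T^m$ in
\[
(\LL^{1/2}-\LL^{-1/2})\Log\Bigl(1+\sum_m[\M_m]_{\vir}T^m\Bigr)
\]
is $\sM_\kappa\sH_{h_m}$ in case \textup{(i)}, and $\sum_{k\ge0}\sA_k(\sH_{h_m-k^2}-\sH_{h_m-(k+1)^2})$ in case \textup{(ii)}.
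\end{prop}

We first construct global versions of the classes $\cB_{d,k}$. In case (i), let $\tM_{m,0}\subset\M_m$ be the substack of $\cO_S$-modules. In case (ii), let $\cC$ be the category of perverse coherent sheaves on $\wt S$ whose direct image is zero or lies in some $\M_m$. It has finite length, and its simple objects are $\cO_e(-1)$ and the lifts of stable sheaves. Let $\tM_{m,k}$ be the stack of its objects of class $m\gamma_0-k\delta$ with no quotient $\cO_e(-1)$.

The map $\tM_{m,k}\to\M_m$ is proper, since it is a relative Quot space of the pull-back of the universal sheaf. By the proof of Proposition~\ref{nodalform}, it is formally isomorphic to the corresponding map in Section~\ref{sec:airy}. We include these finitely many isomorphisms in the data defining a chart.

Define $\cB_{m,k}\in K(M)$ as in \eqref{localBPS}, with $\chi=-\gamma^2/2$ for $\gamma=m\gamma_0-k\delta$. We claim that
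\begin{equation}\label{intB}
\int_M\cB_{m,k}=\sH_{h_m-k^2}.
\end{equation}
In case (i), where $k=0$, this is \eqref{surface}. In case (ii), give $\cC$ the slope $-k/m$, so that $\cO_e(-1)$ has slope $+\infty$. Semistability for this slope is twisted Gieseker semistability of perverse coherent sheaves, with a small twist along $e$. It is therefore induced by a Bridgeland stability condition \cite[Section 2]{MYY}. This condition is generic, because all stable factors have proportional classes.

The quantities $\LL^{-\gamma^2/2}\e(-)$ are multiplicative for extensions with no maps from subobject to quotient, since the relevant $\Ext^2$ then vanishes. So the series of the $\tM_{m,k}$ is the series of $\cC$ divided by that of the sums of $\cO_e(-1)$. By Harder--Narasimhan filtrations, it is the product of the series \eqref{surface} over all finite slopes. This proves \eqref{intB}.

Next we stratify $M$. Let $U_\gamma\subset M^s_\gamma$ be the open set of lifts $\wt E$ of stable sheaves with Mukai vector $\gamma$. In case (i) it is all of $M^s_\gamma$. Given vectors $\gamma_i$ and multiplicities $d_i$, let $\wt Z\subset\prod U_{\gamma_i}$ be the complement of the diagonals. The map $(E_i)\mapsto\bigoplus E_i^{d_i}$ is a Galois covering of a stratum $Z\subset M$. Its group $\Gamma$ permutes the indices with equal $(\gamma_i,d_i)$.

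Charts respect these strata and coverings. Indeed, they are determined by the stabilizer groups and by the largest $k$ for which $\tM_{m,k}$ has a non-empty fiber. We call a complex on $M$ \emph{tame} if its cohomology sheaves become constant on every $\wt Z$.

\begin{lem}\label{tame}
The complex $p_!\varphi$ is tame. So are the direct images, with compact supports, of the constant sheaves of the $\tM_{m,k}$.
\end{lem}

\begin{proof}
In the chart at a point of $Z$, the stratum is obtained by adding scalars to the loops of $\overline Q$. These translations preserve $W$ and the preprojective relations. So the cohomology sheaves are local systems on $Z$.

The diagonals have codimension at least two, so $\pi_1(\wt Z)=\prod\pi_1(U_{\gamma_i})$. This settles case (i). In case (ii), $M_\gamma^s$ is simply connected. So it remains to consider the monodromy around a prime divisor $D\subset M^s_\gamma\setminus U_\gamma$, where $U_\gamma\ne\emptyset$.

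Let $F_j$ be the distinct simple factors in $\cC$ of a general member of $D$, with classes $\alpha_j$ and multiplicities $n_j$. By stability there are at least two of them, and their $\Ext$ quiver is connected. All pairings in $\Z\gamma_0\oplus\Z\delta$ are even. Hence $b_j=\sum_{i\ne j}n_i\langle\alpha_i,\alpha_j\rangle\ge2$.

By \cite[Theorem 6.3]{CB}, the stable objects with these factors form a family of dimension at most $h(\gamma)-\sum h(\alpha_j)$. The factors have $2\sum h(\alpha_j)$ moduli. Since $\dim D=2h(\gamma)-1$, we get $h(\gamma)-\sum h(\alpha_j)\le1$, that is,
\[
\sum_j\bigl(n_j\langle\gamma,\alpha_j\rangle-2h(\alpha_j)\bigr)\le0 .
\]
If $\alpha_j^2\ge0$, the $j$-th term is $(n_j^2-1)\alpha_j^2+n_jb_j-2\ge0$. If $\alpha_j^2=-2$, it is $n_j\langle\gamma,\alpha_j\rangle=n_j(b_j-2n_j)$. This is also non-negative, because $\langle\gamma,\alpha_j\rangle=\dim\Ext^1(\wt E,F_j)$ for $\wt E\in U_\gamma$.

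So every term vanishes. Thus $b_j=2n_j$ for all $j$, and $n_j=1$ whenever $\alpha_j^2\ge0$. Considering a smallest $n_j$ shows that there are exactly two factors, with $n_1=n_2$ and $\langle\alpha_1,\alpha_2\rangle=2$. If both are spherical, then $\gamma$ is isotropic and hence primitive. So $n_1=n_2=1$ in all cases.

Now let one summand $E_i$ tend to a general point of $D$, and take the chart at the limit in $M$. Up to a ball and the removal of diagonals, the corresponding branch of $\wt Z$ is a punctured quadric cone.
\begin{itemize}
\item If one factor is $\cO_e(-1)$, the cone consists of the matrices $Y\in\mathfrak{gl}_2$ with $Y^2=0$, at the vertex of the other factor.
\item Otherwise the two vertices are joined by two arrows $\xi_1,\xi_2$ of $Q$, which we orient in the same direction. The cone is their Hamiltonian reduction in dimension $(1,1)$, with $Y=0$.
\end{itemize}
The fundamental group of the punctured cone is generated by a loop in a ruling. The ruling with coordinate $Y_{12}$, respectively $\xi_1\xi_2^*$, is a free orbit of a $\C^*$-action on the whole local model. This action is conjugation by $\mathrm{diag}(\tau,1)$ on $\C^2$, respectively $(\xi_1,\xi_1^*)\mapsto(\tau\xi_1,\tau^{-1}\xi_1^*)$. It preserves $W$ and the preprojective relations. Our complexes are equivariant for it, so the monodromy is trivial.
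\end{proof}

\begin{proof}[Proof of Proposition~\ref{single}]
A tame complex determines, for each stratum $Z$, a complex $V_Z$ of Hodge structures with a $\Gamma$-action. Its integral is $\sum_Z\e((H_c^*(\wt Z)\otimes V_Z)^\Gamma)$. This depends only on the $\Gamma$-equivariant Hodge numbers of the $V_Z$.

The direct sum maps of $M$ become trivial coverings over $\wt Z$, with sheets indexed by the ways of splitting the $d_i$. So tame classes form a $\lambda$-ring, and its operations are given by universal induction formulas on the $V_Z$. In case (ii), consider the two tame classes
\[
p_!\varphi\qquad\text{and}\qquad
\Exp\Bigl(\sum_m\sum_{k\ge0}\frac{\sA_k(\cB_{m,k}-\cB_{m,k+1})}{\LL^{1/2}-\LL^{-1/2}}\Bigr).
\]
We show that they have the same equivariant Hodge numbers on each $Z$.

Choose one stable sheaf for each distinct vector among the $\gamma_i$, and let $Q$ be the quiver of these sheaves. Take the chart at the point where all summands with equal Mukai vectors coincide. Choose one loop of $Q$ at each vertex which has a loop. Let $\Sigma\subset M_Q$ be the submonoid on which all other arrows vanish. It is a product of copies of $\Sym\A^1$ and $\mathbb N$, and it is closed under taking summands.

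In the chart, the configurations in $\Sigma$ with multiplicities $d_i$ lie in $Z$. Over them, $\wt Z$ is the connected covering which labels the eigenvalues. So $V_Z$, with its $\Gamma$-action, can be read off from the restriction to $\Sigma$. The same holds for all smaller dimension vectors, and the $\lambda$-operations on $\Sigma$ obey the same induction formulas. Our claim therefore follows from Lemma~\ref{kuo} and Proposition~\ref{localformula}.

The two classes thus have equal integrals, and \eqref{intB} gives the result. Case (i) is the same, with numerator $\sM_\kappa\cB_{m,0}$.
\end{proof}

\subsection{Contribution of the general fibers}
Let $\gamma_0\in\wt\Lambda$ be primitive, and let $H$ be generic. Let $C^\circ\subset C'$ be a dense open set over which $H$ is generic on each fiber and all stable factors under consideration have Mukai vectors in $\Z\gamma_0$. Let $X^\circ=\pi^{-1}(C^\circ)$, and let $\M^\circ_m\subset\M(m\gamma_0)$ be the open substack of sheaves supported in $X^\circ$.

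\begin{prop}\label{horizontal}
The coefficient of $T^m$ in
\[
(\LL^{1/2}-\LL^{-1/2})\Log\Bigl(1+\sum_m[\M^\circ_m]_{\vir}T^m\Bigr)
\]
is $\LL^{-h_m-1/2}\e(\Hilb^{h_m}(X^\circ/C^\circ))$.
\end{prop}

\begin{proof}
We may assume $\gamma_0^2\ge-2$. Let $\mathcal K$ be the direct image of $\varphi$ on $\Sym C^\circ$, with compact supports. Consider the stratum $C_\lambda$ of cycles $\sum m_jc_j$ with fixed multiplicities. Let $i\colon\mathfrak S\to\M^\circ_m$ be the substack of sheaves over $C_\lambda$ which are modules over the reduced fibers.

In a chart we have $W=\tr(\omega\mu)$, and $\mathfrak S$ is the locus where $\omega$ is scalar on each fiber. The potential is linear in the trace-free part of $\omega$. Contracting that part has two consequences. First, by dimensional reduction,
\[
i^!\varphi=\epsilon\otimes\LL^{-\sum_jh_{m_j}}
\]
for a rank one local system $\epsilon$ on $\mathfrak S$. Second, the $!$-restriction of $\mathcal K$ to $C_\lambda$ is the direct image of $i^!\varphi$. Here we use that the good moduli space is proper over $\Sym C^\circ$.

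We claim that $\epsilon$ is trivial. The stabilizers are connected, and the moduli spaces of semistable sheaves on the fibers are simply connected. So $\epsilon$ descends to $C_\lambda$. This is an open subset of a product of symmetric powers of $\PP^1$, which is simply connected. It therefore suffices to prove triviality near every point of that product.

On each fiber $X_c$ choose a simple semistable sheaf $E_c$ with Mukai vector $\gamma_0$. On a smooth fiber, take one which is stable for a generic small twist. On a nodal fiber, take one with $k=0$. Such sheaves exist: a stable sheaf exists by properness, and in its chart we may take $Y$ of maximal rank with $Y^2=0$.

The chart at $\bigoplus E_{c_j}^{m_j}$ has potential $\tr(\omega\mu)$, and it covers the nearby part of $C_\lambda$. Along $\mathfrak S$, this potential is the sum of the potentials of the eigenspaces of $\omega$ and a non-degenerate quadratic form in the off-diagonal blocks. That form pairs the blocks of $\xi$ with those of $\xi^*$. It has the maximal isotropic subbundle $\xi^*=0$, invariant under permutation of the eigenspaces, so it contributes only a Tate twist. Dimensional reduction on the diagonal blocks is canonical as well. This proves the claim.

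Thus the $!$-restriction of $\mathcal K$ to $C_\lambda$ is $\boxtimes_j(\LL^{-1}\cV_{m_j})$. Equivalently, the Verdier dual of $\mathcal K$ restricts to $\boxtimes_j\cV_{m_j}^\vee$. Applying \eqref{euler} and dualizing again, we obtain
\[
[\mathcal K]=\Exp\bigl(\Delta_*\LL^{-1}\Log(1+\textstyle\sum_m\cV_m)\bigr).
\]
Now use Proposition~\ref{family} and integrate.
\end{proof}

\subsection{Refined Donaldson--Thomas invariants}
\begin{thm}\label{thm:sheaves}
For $r\ge0$, $\beta>0$ and $(r,a)\ne(0,0)$ we have $\Omega(r,\beta,a)=\Omega_{\beta,ra}$.
\end{thm}

\begin{proof}
Choose $H$ generic for $v=(r,\beta,a)$, so that only classes on the ray of $v$ matter in \eqref{BPSdef}. A class on a smooth fiber whose period vanishes identically can be transported to a nodal fiber. It then lies in $\Lambda$, by \eqref{general}. So, by boundedness, only finitely many smooth fibers carry a relevant stable sheaf with Mukai vector outside $\wt\Lambda$. Hence we can choose $C^\circ$ as above.

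By \eqref{integral}, the series \eqref{BPSdef} is the product of a factor for $C^\circ$ and one factor for each remaining fiber. Their logarithms add. Proposition~\ref{single}(ii) gives the Airy terms of $\mathsf G_{h(\beta)-ra}$.

On a remaining smooth fiber, refine $H$-stability by a generic small twist, and factor again by Harder--Narasimhan filtrations. By Proposition~\ref{single}(i), each vector $(r,\alpha,a)$ with $\alpha$ of degree $\beta$ contributes $\sM_\kappa\sH_{h(\alpha)-ra}$. For $\alpha\notin\Lambda$ these terms form the first sum in $\Omega_{\beta,ra}$. For $\alpha=\beta\in\Lambda$ we have $\kappa=\infty$. These terms combine with Proposition~\ref{horizontal} to give the relative Hilbert scheme over all of $C'$.
\end{proof}

For example, $\sA_1=0$, and so $\mathsf G_1=\LL^{-3/2}\e(X)$. This agrees with the fact that $X$ parametrizes the ideal sheaves of points in its fibers.

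\section{Wall-crossing formula for $K3$ fibrations}

\subsection{Stability conditions}
We use the categories of \cite{To2} and \cite[Section 4]{GST}. Give sheaves supported on fibers the slope $H\beta/r$. Let $\mathsf T$ and $\mathsf F$ be generated by the slope semistable sheaves of slope $>0$ and $\le0$ respectively. There are hearts
\[
\mathsf B=\langle\mathsf F,\mathsf T[-1]\rangle,\qquad
\mathcal A=\langle\pi^*\Pic\PP^1,\mathsf B\rangle,
\]
and $\mathsf B$ consists of the objects of rank zero in $\mathcal A$. For an object of $\mathcal A$ write
\[
\ch=(\mathrm{rank},-r[X_c],-\beta,-n),\qquad a=r+n,\qquad d=H\beta .
\]
Then $d\ge0$. An object of $\mathsf B$ with $d=0$ has $r\le0\le n$.

For $w>0$ put $\nu_w=(n-wr)/d$, with $\nu_w=+\infty$ if $d=0$. This is the slope function of a Bridgeland stability condition with heart $\mathsf B$ \cite[Lemma 4.1]{GST}. We use the following standard properties, as in \cite{To1,To2,GST}. For a fixed class with $d>0$, the semistable objects form a constructible set of finite type, and the walls in $w$ are locally finite. For $w\gg0$ these objects are the shifts of Gieseker semistable sheaves if $r\ge0$, and the shifts of their derived duals if $r<0$.

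\begin{lem}\label{bog}
A $\nu_w$-semistable object with $d>0$ satisfies $ra\le2d^2$. For $(r,a)\ne(0,0)$, the BPS invariant of such objects of class $(r,\beta,a)$ is $\Omega_{\beta,ra}$.
\end{lem}

\begin{proof}
A stable sheaf, or its lift to $\wt S$, has Mukai vector of square at least $-2$. The Hodge index theorem then gives $ra\le2d^2$. This proves the inequality for $w\gg0$. On a line $\nu_w=\mathrm{const}$, the quantity $ra/d^2$ is a convex function of $r/d$. So the inequality passes from stable factors to their sum, and follows for all $w$ by induction on $d$.

By \eqref{integral} and the vanishing of the Euler form, the BPS invariants are independent of $w$. For $w\gg0$ apply Theorem~\ref{thm:sheaves}, with the orientation transported by the shift or the duality. Duality changes $(r,a)$ into $(-r,-a)$, which preserves $ra$.
\end{proof}

\subsection{Wall-crossing formula}
\begin{thm}\label{thm:wall}
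The formula \eqref{product} holds.
\end{thm}

\begin{proof}
Fix $d_0$ and consider only objects with $d\le d_0$. Let $\theta\in\mathbb R$. Call an object $I\in\mathcal A$ of rank one a $(w,\theta)$-\emph{pair} if its non-zero subobjects in $\mathsf B$ have $\nu_w\le\theta$ and its non-zero quotients in $\mathsf B$ have $\nu_w\ge\theta$. Let $P_{w,\theta}$ be $\LL^{1/2}-\LL^{-1/2}$ times the generating series of their refined invariants, with monomials $s^rq^nt^\beta$.

\begin{step}
The initial chamber.
\end{step}
Take $-1/d_0<\theta<0$ and $w$ small. Lemma~\ref{bog} bounds $|r|$ for semistable objects with $rn\ge0$. It follows that a semistable object with $d>0$ has $\nu_w>\theta$ if $n\ge0$, and $\nu_w<\theta$ if $n<0$.

Let $I$ be a pair. It is trivial away from finitely many fibers. So there are maps $L_1\to I\to L_2$, generically isomorphisms, with $L_i\in\pi^*\Pic\PP^1$. Since $\Hom(\mathsf B,L_1)=0$, the first map is injective. The Harder--Narasimhan factors of $I/L_1$ have $n\ge0$, and so $n(I)\ge0$.

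Let $K$ be the kernel of the second map. Its Harder--Narasimhan factors have $n<0$. The object $L_2/L_1$ is an iterated extension of the sheaves $\cO_{X_c}$. These are simple in $\mathsf B$, because objects with $d=n=0$ are pure sheaves and the fibers are integral. So $I/K$, which lies between $L_1$ and $L_2$, belongs to $\pi^*\Pic\PP^1$. Thus $n(K)=n(I)\ge0$, and $K=0$.

Conversely, these line bundles are pairs, and they are rigid. Therefore $P_{w,\theta}=\sum_{r\in\Z}s^r$.

\begin{step}
The final chamber.
\end{step}
Fix the class $(1,0,-\beta,-n)$. Take $\theta\gg0$ and $w>2d_0^2+\theta d_0$. By Lemma~\ref{bog}, a semistable object has $\nu_w<\theta$ if $r>0$, and $\nu_w>\theta$ if $r<0$. So subobjects of a pair $I$ in $\mathsf B$ have $r\ge0$, and quotients have $r\le0$. Hence $\mathcal H^0(I)$ is torsion free and $\dim\mathcal H^1(I)\le1$.

It follows that $\mathcal H^0(I)$ is the ideal sheaf of a subscheme $Z$ of dimension at most one, and that $n=\chi(\cO_Z)+\chi(\mathcal H^1(I))$. The first term is bounded below in terms of $d_0$. The second is at least $\theta$ if $\mathcal H^1(I)$ is one dimensional. So $\mathcal H^1(I)$ has finite length. Moreover $\Hom(\cO_{\rm pt}[-1],I)=0$. Thus $I$ is a stable pair; see \cite[Section 3]{To3}.

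Conversely, let $I=(\cO_X\to F)$ be a stable pair. A quotient of $I$ in $\mathsf B$ has $\mathcal H^1$ of finite length. So it has $r<0$ or $d=0$, and there is no semistable destabilizing quotient. A semistable destabilizing subobject has $\mathcal H^0=0$ and $r\le0$, so it is $F'[-1]$ for some $F'\subset F$. But $\chi(F')$ is bounded above in terms of $n$ and $d_0$, which excludes this for $\theta\gg0$.

Hence the coefficient of $s^0q^nt^\beta$ in $P_{w,\theta}$ is $[\mathcal P_n(X,\beta)]_{\vir}$.

\begin{step}
Crossing the walls.
\end{step}
The walls are the lines $n=wr+\theta d$ for the classes allowed by Lemma~\ref{bog}. Only finitely many of them meet a bounded region. Join the two chambers by a path which crosses one line at a time.

At a crossing, let $\mathcal W$ be the category of $\nu_w$-semistable objects of slope $\theta$. Denote by $+$ the side on which their classes have $\nu_w>\theta$, and by $-$ the other side. The pairs on the wall are exactly the extensions with subobject in $\mathcal W$ and quotient a $+$ pair. They are also exactly the extensions with subobject a $-$ pair and quotient in $\mathcal W$. Both filtrations are unique. By induction on the walls and on $d$, this shows that the pairs of a given class form a constructible set of finite type.

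We have $\chi(I,G)=-(r+a)$ for $G\in\mathcal W$ of class $(r,\beta,a)$, and $\LL^{\pm(r+a)/2}q^n$ is a line element. So \eqref{integral} and Lemma~\ref{bog} give
\[
P_-=P_+\cdot\Exp\Bigl(\sum[r+a]\,\Omega_{\beta,ra}\,s^rq^{a-r}t^\beta\Bigr),
\]
summed over the classes on the wall. Classes with $r=a=0$ cancel.

Along the whole path, as $\theta\to\infty$, the classes with $r\ge0$, $n\ge0$ pass from $+$ to $-$. Those with $r<0$, $n<0$ pass from $-$ to $+$. The other classes have no net effect. The first range is $a\ge r\ge0$. In the second range substitute $(-a,-r)$ for $(r,a)$. This preserves $ra$ and $a-r$, reverses the sign of $[r+a]$, and gives the range $r>a>0$.

Since the initial series is $\sum_rs^r$, taking the coefficient of $s^0$ amounts to setting $s=1$ in the product of the wall-crossing factors. This gives \eqref{product}.
\end{proof}

\subsection{Refined Pairs/Noether--Lefschetz correspondence}
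The number $NL^\pi_{h,\beta}$ is half of the Noether--Lefschetz number \cite{MP} of a resolved double cover of $\pi$. The Hodge bundle of $\pi$ has degree $2$. So, by \eqref{general}, this number is the sum of the $\kappa(c,\alpha)$ with $\alpha$ of degree $\beta$ and $h(\alpha)=h$, with two corrections when $\beta\in\Lambda$. One adds $-2$ if $h=h(\beta)$, and $N$ if $h=h(\beta)-k^2$ for some $k\ge1$.

\begin{thm}\label{thm:NL}
The formula \eqref{PNL} holds for every $\beta>0$.
\end{thm}

\begin{proof}
We pass to virtual Poincar\'e polynomials without changing notation. Then $\sM_\kappa=\kappa$ and $\sA_0=u^{-1}$. By \eqref{SY}, $\sA_k=k-1$ for odd $k$, and $\sA_k=k-2-u$ for even $k>0$.

Let $\mathbb V$ be the graded local system of cohomology groups of the fibers of $\Hilb^h(X'/C')$, normalized by $\LL^{-h}$. Put $L_k=\sH_{h-k^2}-\sH_{h-(k+1)^2}$. The local monodromy at a node is induced by a reflection. By G\"ottsche's formula, taking its trace multiplies $\sum\sH_h\qq^h$ by
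\[
\prod_{n\ge1}\frac{1-\qq^n}{1+\qq^n}=\sum_{k\in\Z}(-1)^k\qq^{k^2}.
\]
So its eigenspaces for $1$ and $-1$ have Poincar\'e polynomials $\sum_{k\text{ even}}L_k$ and $\sum_{k\text{ odd}}L_k$, summed over $k\ge0$.

Let $\mathsf I_h$ be the Poincar\'e polynomial of the global invariants of $\mathbb V$, and let $j\colon C'\to\PP^1$ be the inclusion. The cohomology of $j_*\mathbb V$ is pure by Zucker's theorem. Its middle Betti numbers are determined by the Euler characteristic. Subtracting the stalks at the nodes, we find that the Hilbert scheme term of $\mathsf G_h$ is
\[
(u+2+u^{-1})\mathsf I_h-2\sH_h+N\sum_{k\text{ odd}}L_k-Nu^{-1}\sum_{k\text{ even}}L_k .
\]
Add the Airy terms and use $\sum_kkL_k=\sum_{k\ge1}\sH_{h-k^2}$. This gives
\begin{equation}\label{G}
\mathsf G_h=-2\sH_h+N\sum_{k\ge1}\sH_{h-k^2}
+(u+2+u^{-1})\Bigl(\mathsf I_h-N\sum_{k\ge2}(-1)^k\sH_{h-k^2}\Bigr).
\end{equation}

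We now determine $\mathsf I_h$. The monodromy group on $\Lambda^\perp_\Q$ is generated by reflections. It acts semisimply, and has no invariants by the global invariant cycle theorem. So the mutually orthogonal connected components of the set of vanishing cycles span non-isomorphic, absolutely irreducible summands. These are sub-variations of Hodge structure. There is only one of them, because $\Lambda^\perp$ contains no Hodge class on a very general fiber.

The group is infinite, since the Hodge bundle has positive degree. An infinite irreducible orthogonal group generated by reflections is Zariski dense, by Clifford's theorem and \cite[Proposition 6.4]{BH}. Therefore
\[
\sum_h\mathsf I_h\qq^h=\frac{I(\qq)}{\mathsf E^{\rho}\prod_n(1-u^2\qq^n)(1-u^{-2}\qq^n)} .
\]
Substitute \eqref{G} in \eqref{product} and use Kronecker's identity, as in \cite{KY}:
\[
\sum_{r\ge0,\,a>0}[r+a]\,q^{a-r}\qq^{ra}
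=\frac{q\,\Pi\,\mathsf E^2}{(1-uq)(1-u^{-1}q)}\prod_{n\ge1}(1-u^2\qq^n)(1-u^{-2}\qq^n).
\]
This turns $\sH_h$ into $R_h$, and the last bracket of \eqref{G} into $D_h$.
\end{proof}

\subsection{The STU model}
Here $\Lambda$ is the hyperbolic plane and $N=528$ \cite{KMPS}. The invariants of $O(20)$ are generated by inner products, so $I(\qq)=1+\qq^2+\qq^3+3\qq^4+\cdots$. Hence
\[
\sum_hD_h\qq^h=\Pi\cdot(1+\qq^2+\qq^3-525\,\qq^4+\cdots).
\]
Write $[j_L,j_R]=[j_L]_q[j_R]_u$. For every positive multiple $\beta$ of the elliptic fiber class, \eqref{PNL} gives
\[
\mathsf N^\beta=488[0,0]+[\tfrac12,0]+[\tfrac12,1].
\]

The terms with $j_L=0$ in the coefficients of $\qq,\qq^2,\qq^4$ in $\Pi$ are $0$, $[0,0]$ and $3[0,0]+[0,1]$. So the part of $D_4$ with $j_L=0$ is $-521[0,0]+[0,1]$. The spin $[0,\frac12]$ does not occur in any $R_h$ or $D_h$, so it arises only from $(u+u^{-1})D_{h(\beta)}$. For $\beta^2=6$ we conclude that
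\[
\mathsf N^\beta_{0,1/2}=-521+1=-520 .
\]
This completes the proof of Theorem~\ref{Cthm}.

\end{document}
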